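\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,palatino}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cT}{\mathcal T}
\newcommand{\load}{\operatorname{load}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\LP}{\mathrm{LP}}

\title{On Edge-Disjoint Paths in Graphs of Constant Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the approximability of maximum edge-disjoint paths in
$6$-edge-connected graphs, up to the exponent of the logarithm. Given a graph
and a list of vertex pairs, the goal is to connect as many pairs as possible by
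paths that share no edge. Rao and Zhou gave a polylogarithmic approximation
when every cut has $\Omega(\log^5 n)$ edges.

First, we show that the odd-degree vertices of a $6$-edge-connected graph can
be paired along paths that are $O(\log n)$-thin with respect to the rest of the
graph. Then, we combine these pairings with tree-cut sparsifiers to obtain a
randomized $\polylog(n)$-approximation, with no congestion, in every
$6$-edge-connected graph.
\end{abstract}

\section{Introduction}
Given an undirected multigraph $G=(V,E)$ and pairs $(u_i,v_i)$ with
$u_i\ne v_i$, the \emph{maximum edge-disjoint paths} problem (EDP) asks for a
largest set of pairs that can be connected by edge-disjoint paths. We write $n$
for the total number of vertices, edges and pairs. We write $\LP$ for the value
of the flow relaxation, in which each pair sends at most one unit and each edge
carries at most one unit.

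In general graphs the best ratio we know of is $O(\sqrt{|V|})$ \cite{CKS06},
and a polylogarithmic ratio is impossible under standard assumptions
\cite{CKN21}. Such ratios are known if paths may share edges: Chuzhoy
\cite{Chu16} obtained one with constant congestion, and Chuzhoy and Li
\cite{CL16} with congestion two. Without congestion, they are known for planar
graphs that are Eulerian or $4$-edge-connected \cite{Kle05,KK13}. When the only
assumption is connectivity, the result of Rao and Zhou \cite{RZ10} requires a
minimum cut of $\Omega(\log^5 n)$. To our knowledge the following question has
been open since their work.

\begin{question}\label{q:main}
Is there a constant $C$ such that EDP has a polylogarithmic approximation in
all $C$-edge-connected graphs?
\end{question}

We borrow one tool, charging to a tree-cut sparsifier, from Haqi and Oveis Gharan \cite{HO26}. An edge
set is $\alpha$-\emph{thin} with respect to a graph $H$ if it crosses each cut
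at most $\alpha$ times as often as $H$ does. They found thin perfect matchings
by allowing the matching to lie outside $H$, letting one tree account for all
cuts, and pairing vertices greedily from the leaves up.

\subsection{Our Contribution}
The standard bad example is a brick wall whose terminals lie on the outer face
in crossing order \cite{GVY97}. Half a unit of flow can be sent for each of
$\Omega(\sqrt n)$ pairs. However, two edge-disjoint paths cannot cross at a
vertex of degree three, so only $O(1)$ pairs can be routed. The obstruction is
parity. Our first result removes the odd degrees while keeping a share of every
cut. Let $d_H(S)$ be the number of edges of $H$ with exactly one end in $S$.

\begin{theorem}[Thin pairing]\label{thm:pairing}
In a $6$-edge-connected graph $G$, the odd-degree vertices can be paired by
edge-disjoint paths whose union $J$ satisfies
\[
d_J(S)\le O(\log n)\,d_{G-J}(S)\qquad\forall S\subseteq V.
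\]
\end{theorem}

Our main result answers Question~\ref{q:main} with $C=6$.

\begin{theorem}[Disjoint paths]\label{thm:main}
There is a randomized polynomial time algorithm that, given an instance of EDP
on a $6$-edge-connected graph, connects at least $\LP/\polylog(n)$ pairs in
expectation by edge-disjoint paths.
\end{theorem}

\paragraph{Discussion.}
Taking six copies of each edge of a connected graph turns routing with
congestion six into EDP on a $6$-edge-connected graph. Hence, by
\cite{ACG10}, a factor $(\log n)^{\Omega(1)}$ is necessary unless
$\mathrm{NP}\subseteq\mathrm{ZPTIME}(n^{\polylog n})$. Our exponent is large
and we have not optimized it. We do not settle connectivity $4$ or $5$, or
general Eulerian graphs.

\subsection{Proof Overview}
For Theorem~\ref{thm:pairing}, take three edge-disjoint spanning trees. Sample
a tree from the union of two of them, and run the greedy pairing on it. The
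third tree is untouched, and every cut is determined by the edges it takes from
that tree. This makes a union bound over all cuts affordable.

For Theorem~\ref{thm:main}, we build an expander by playing the cut-matching
game in disjoint, well-linked vertex sets called routers. Each router must
carry two flows, and their overlap is the source of congestion in \cite{CL16}.
We delete a thin pairing to make the router Eulerian. The two flows can then be
uncrossed everywhere except at a set of vertices whose size is proportional to
the boundary of the router. What remains is a graph whose size is nearly linear
in the width of the game, and such a graph contains a large expander.

This plan needs routers with small boundary, whereas the graph may contain
well-linked sets far larger than the number of pairs. A tree-cut sparsifier
resolves this. We go to the busiest tree node that can be reached from the
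terminals along heavily loaded edges, and build the routers at its scale.
Charging to tree edges then bounds every router's boundary. It also shows that
the terminals can reach the expander.

\subsection{An Application to Routing with Congestion}
Adding five copies of each edge of a spanning tree makes any connected graph
$6$-edge-connected. So congestion can be confined to a tree chosen in advance.

\begin{corollary}
For any connected graph and any spanning tree $T$ of it, one can route
$\LP/\polylog(n)$ pairs with congestion at most six on $T$ and at most one on
all other edges.
\end{corollary}

\subsection{Credit to Earlier Work}
Our use of tree loads follows \cite{HO26}, where greedy pairing also appears. Correcting parity
inside one of several disjoint trees is due to Jaeger \cite{Jae79}, and
counting cuts through a spanning tree appears in Karger \cite{Kar00}. For
sufficiently large constant connectivity, a stronger form of
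Theorem~\ref{thm:pairing} follows from the recently announced strong thin tree
theorem \cite{Ope26}, which we do not use. Lemma~\ref{lem:two} rests on the
idea of Rothschild and Whinston \cite{RW66}.

The routing framework is also inherited. Well-linked decompositions and
grouping come from Chekuri, Khanna and Shepherd \cite{CKS05}, and the use of
the cut-matching game for routing from \cite{RZ10}.
Lemmas~\ref{lem:routers} and~\ref{lem:tree} adapt arguments of
\cite{Chu16,CL16,CC16}. We prove them in full because we need routers that are
induced subgraphs of the given graph.

\section{Preliminaries}
We write $x\gtrsim y$, or $y\lesssim x$, if $x\ge y/\polylog(n)$ with an
absolute exponent. A \emph{weight} is a function
$\nu:V\to\mathbb Z_{\ge0}$. It is \emph{$\beta$-linked} in a graph if
\[
\min\{\nu(S),\nu(V-S)\}\le\beta\,d(S)\qquad\forall S\subseteq V.
\]
A \emph{demand} is a function $b:V\to\mathbb R$ with sum zero. By max-flow
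min-cut, if $\nu$ is $\beta$-linked, then every demand with $|b|\le\nu$ can be
routed with congestion $\beta$. A graph has \emph{expansion} $\phi$ if the
all-ones weight is $1/\phi$-linked.

A graph $X$ is \emph{immersed} in $G$ if $V(X)\subseteq V(G)$ and the edges of
$X$ are represented by edge-disjoint trails of $G$ with the same ends. Its
maximum degree is then at most that of $G$.

\subsection{Loads on a Tree-Cut Sparsifier}
Let $\cT$ be a tree that has the vertices of a graph among its leaves. The
\emph{load} of a tree edge $f$ is the number of graph edges whose tree path uses
$f$. It equals $d(V_f)$, where $V_f$ is the set of vertices on one side of $f$.

\begin{theorem}[\cite{RS14,ADK25}]\label{thm:sparsifier}
For some $q=O(\log^{3/2}n\log\log n)$, one can compute such a tree in
polynomial time with the following property. For every cut $(S,V-S)$, some set
$C(S)$ of tree edges of total load at most $q\,d(S)$ separates $S$ from $V-S$.
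\end{theorem}

The usual statement has edge weights in place of loads. Those weights are at
least the loads, so this form follows. We take $C(V-S)=C(S)$.

For any tree node $z$, at least one of $S$ and $V-S$ has no vertex in the
component of $z$ in $\cT-C(S)$. We call such a side \emph{far from $z$}. Let
$F_z$ be the set of graph edges whose tree path contains $z$, and let
$\mu_z(v)$ be the degree of $v$ in $F_z$. A \emph{centroid} of $\nu$ is a node
whose removal leaves components of weight at most $\nu(V)/2$.

\begin{proposition}[Charging to tree edges]\label{prop:charge}
Let $z$ be a tree node.
\begin{enumerate}
\item[(a)] The weight $\mu_z$ is $2q$-linked.
\item[(b)] Suppose $z$ is a centroid of $\nu$, and
$\min\{\nu(V_f),\nu(V-V_f)\}\le\beta\load(f)$ for every tree edge $f$. If $S$
is far from $z$, then $\nu(S)\le\beta q\,d(S)$.
\item[(c)] Suppose $z$ is a centroid of a $\beta$-linked weight $\nu$, and
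$\nu(v)<\nu(V)/2$ for all $v$. Then $\nu(V)\le2\beta|F_z|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $V_f$ to be the side away from $z$, and let $S$ be far from $z$.
An edge of $F_z$ with an end in $S$ uses an edge of $C(S)$ on its way to $z$.
There are at most $q\,d(S)$ such edges, which gives (a).
For (b), the sets $V_f$ with $f\in C(S)$ cover $S$, and each has weight at most
$\beta\load(f)$.
In (c), the node $z$ is not a graph vertex. So the sets $V_f$ with $f$ incident
to $z$ partition $V$, and the loads of these edges sum to $2|F_z|$.
\end{proof}

Testing each tree edge and applying (b) gives the following.

\begin{corollary}\label{cor:sparse}
Given $\nu$ and $a>0$, in polynomial time we either find $S$ with
$0<\nu(S)\le\nu(V-S)$ and $d(S)\le a\,\nu(S)$, or conclude that $\nu$ is
$q/a$-linked.
\end{corollary}

\begin{lemma}[Extracting an expander]\label{lem:extract}
Let $Y$ have $N$ vertices and a nonzero weight $\nu$. Suppose every cut with at
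least a quarter of the weight on each side has at least $h>0$ edges. Then we
can find an induced subgraph with more than three quarters of the weight and
expansion $h/(2qN\log_2N)$.
\end{lemma}

\begin{proof}
Split $Y$ recursively by Corollary~\ref{cor:sparse}, with the all-ones weight
and $a=h/(2N\log_2N)$. A vertex is on the smaller side at most $\log_2N$ times,
so fewer than $h$ edges are cut. If no final part had more than three quarters
of the weight, some union of parts would violate the hypothesis.
\end{proof}

\subsection{Greedy Pairing and Grouping}
Let $O$ be an even set of vertices of a rooted tree. The pairing algorithm of
\cite{HO26} works from the leaves up. Each node pairs the unmatched elements of
$O$ that have reached it and passes at most one to its parent. The resulting
paths are therefore edge-disjoint. The same procedure forms larger groups.

\begin{lemma}[Grouping]\label{lem:group}
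Suppose at least $g$ tokens lie on the vertices of a connected graph. We can
partition them into groups of size between $g$ and $3g$ that lie in pairwise
edge-disjoint connected subgraphs.
\end{lemma}

\begin{proof}
Process a rooted spanning tree from the leaves up. A node adds its own tokens
and its children's leftover sets to a pool, one at a time. Whenever the pool
has at least $g$ tokens, it becomes a group, together with the edges its tokens
have travelled. This group has fewer than $2g$ tokens. The leftover passes to
the parent. Finally, join the root's leftover to a group formed as near to the
root as possible. No other group uses the connecting path.
\end{proof}

\subsection{Other Tools}
All the following results have polynomial time algorithms.

\begin{theorem}[Forest union {\cite[Chapter 51]{Sch03}}]\label{thm:union}
The largest total size of three edge-disjoint forests in a graph on $N$
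vertices is $\min_{\mathcal P}\,[e(\mathcal P)+3(N-|\mathcal P|)]$. Here
$\mathcal P$ ranges over vertex partitions and $e(\mathcal P)$ counts the edges
between parts.
\end{theorem}

\begin{theorem}[Swap rounding \cite{CVZ10}]\label{thm:swap}
Given two edge-disjoint spanning trees, one can sample a spanning tree $T$ from
their union such that $\Pr[|T\cap A|>3|A|/4]\le e^{-|A|/24}$ for every subset
$A$ of the union.
\end{theorem}

\begin{theorem}[Element connectivity \cite{HOe96,CK14}]\label{thm:element}
Suppose no two terminals of a graph can be separated by deleting fewer than $w$
elements, where an element is an edge or a non-terminal. Then any edge between
two non-terminals can be either deleted or contracted so that this remains
true.
\end{theorem}

\begin{theorem}[\cite{Win89,FR94}]\label{thm:win}
Let $H$ be connected, and suppose $H-W$ has at most $3|W|+2$ components for
every vertex set $W$. Then $H$ has a spanning tree of maximum degree at most
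$5$, and one of maximum degree at most $6$ can be found.
\end{theorem}

\begin{theorem}[Cut-matching game \cite{KRV09}]\label{thm:krv}
Let $w\le n$ be even. In each round one player bisects $[w]$, and the other
returns a perfect matching across the bisection. For some $m=O(\log^2n)$, the
first player has a randomized strategy under which the union of $m$ matchings
has expansion $1/2$ with probability at least $1/2$.
\end{theorem}

\begin{theorem}[Routing in expanders \cite{LR99}]\label{thm:lr}
In a graph with $N$ vertices, maximum degree $\Delta$ and expansion $\phi$, one
can send $1/N$ units between all pairs simultaneously, with congestion
$O(\log N/\phi)$, on paths of length $O(\Delta\log N/\phi)$.
\end{theorem}

We use the last theorem as follows. Given pairs with distinct ends, send each
through a uniformly random midpoint along random flow paths. Each walk meets
$O(\Delta\log^2N/\phi^2)$ others in expectation. So if
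$\Delta,1/\phi\lesssim1$, a greedy choice connects an expected $1/\polylog(n)$
fraction of the pairs by edge-disjoint paths.

\section{$O(\log n)$-Thin Pairings}
In this section we prove Theorem~\ref{thm:pairing}. It is the case $R=V$ of the
next lemma. Induced subgraphs need not be highly connected, so the lemma allows
a few edges to be copied.

\begin{lemma}\label{lem:pairing}
Let $G$ be $6$-edge-connected and let $G[R]$ be connected. We can add at most
$d_G(R)/2$ parallel copies of edges to $G[R]$, at most three per edge, to
obtain a graph $Y$ with the following property. With probability at least
$1-2n^{-3}$ we find edge-disjoint paths pairing the odd-degree vertices of $Y$,
whose union $J$ satisfies
\[
d_J(S)\le96\ln n\cdot d_{Y-J}(S)\qquad\forall S\subseteq R.
\]
In particular, $Y-J$ is connected and Eulerian.
\end{lemma}

\begin{proof}
A partition $\mathcal P$ of $R$ with at least two parts satisfies
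$2e(\mathcal P)+d_G(R)\ge6|\mathcal P|$. By Theorem~\ref{thm:union}, $G[R]$ has
three disjoint forests of total size at least $3(|R|-1)-d_G(R)/2$. Complete
them to spanning trees $T_1,T_2,T_3$ with new copies of edges. This defines
$Y$.

Sample $T\subseteq T_2\cup T_3$ by Theorem~\ref{thm:swap}. Pair the odd-degree
vertices of $Y$ greedily on $T$, and let $J\subseteq T$ be the union of the
paths.

Fix a cut with $j\ge1$ edges of $T_1$, and let $A$ be its set of edges in
$T_2\cup T_3$. If $|A|\le96j\ln n$, the inequality holds because
$T_1\subseteq Y-J$. Otherwise, with probability at least $1-n^{-4j}$ a quarter
of $A$ lies outside $T$, and then $d_J(S)\le3d_{Y-J}(S)$. A cut is determined
by its edges in $T_1$, so at most $n^j$ cuts have a given value of $j$. The
total failure probability is at most $\sum_{j\ge1}n^{-3j}\le2n^{-3}$.
\end{proof}

Even degrees allow two flows to survive the removal of all uninvolved vertices.

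\begin{lemma}[Keeping two flows]\label{lem:two}
Let $H$ be an Eulerian digraph. Let $b_1,b_2$ be integral demands, each
routable in $H$ with congestion one, and let $Z$ contain their supports. We can
find an undirected graph on $Z$, immersed in the underlying graph of $H$, in
which each of $b_1,b_2$ can be routed by edge-disjoint paths.
\end{lemma}

\begin{proof}
Let $O_i$ be the orientation obtained by reversing an integral flow for $b_i$.
In $O_i$, indegree minus outdegree equals $2b_i$.

At a vertex outside $Z$, classify each incident edge by its directions in $O_1$
and $O_2$. Both orientations are balanced there. Hence the types (in, in) and
(out, out) are equally numerous, and so are (in, out) and (out, in). Pair the
edges of opposite types.

These pairings decompose $H$ into trails that are consistently directed in both
orientations. Discard the closed trails and regard the others as edges on $Z$.
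Both orientations keep their imbalances. So each $b_i$ is routable in the new
graph with congestion $1/2$, and flow integrality completes the proof.
\end{proof}

\section{$\polylog(n)$-Approximation for Edge-Disjoint Paths}
In this section we prove Theorem~\ref{thm:main}. We reduce it to the following
proposition, in which $\Delta=25$.

\begin{proposition}[Routing in one piece]\label{prop:piece}
Let $G$ be $6$-edge-connected with maximum degree at most $\Delta$. Let
$Q=G[U]$ be connected and contain $k$ pairs, with $d_G(U)\le k$. Let $\tau(v)$
count the terminals at $v$. Suppose $\tau(v)\lesssim1$ for all $v$, and $\tau$
is $\beta_0$-linked in $Q$ with $1\le\beta_0\lesssim1$. Then we can connect
$\gtrsim k$ pairs in expectation by edge-disjoint paths in $Q$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\LP=O(1)$, route one pair. Otherwise, independent randomized rounding
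gives, with constant probability, paths for $k_0\ge\LP/2$ pairs with congestion
at most $c_0=O(\log n)$.

Replace each vertex of degree $D$ by a $D\times D$ grid with six copies of each
grid edge, and attach its $i$-th edge at $(i,i)$. The new graph is
$6$-edge-connected and has maximum degree at most $25$. A path entering by edge
$i$ and leaving by edge $j$ follows row $i$ and then column $j$, so the
congestion is still at most $c_0$. Place the terminals at the ends of the
lifted paths. Edge-disjoint paths in the new graph project to edge-disjoint
walks in the old one. From now on $n$ is the size of the new instance, which is
polynomial in the old size.

Split the graph recursively into components and along the cuts of
Corollary~\ref{cor:sparse}. Use the terminals of the surviving pairs as the
weight, and $a=1/(8c_0\log_2(2k_0))$. Discard a pair as soon as its path is
cut. A terminal is on the lighter side at most $\log_2(2k_0)$ times, so at most
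$k_0/(4c_0)$ edges are cut.

Thus at least $3k_0/4$ pairs survive, and the boundaries of the pieces sum to
at most $k_0/2$. The pieces with at least as many pairs as boundary edges
therefore contain at least $k_0/4$ pairs. Apply Proposition~\ref{prop:piece} to
each of them, with $\beta_0=q/a$ and $\tau\le\Delta c_0$.
\end{proof}

It remains to prove the proposition. Cuts are now taken in $Q$ unless stated
otherwise. With $m$ from Theorem~\ref{thm:krv}, set
\[
s=(2m+1)^3,\quad t=s^2,\quad B=81tq,\quad
\varepsilon=\frac{t}{B^2\log_2(4n)},\quad\beta=\frac{8q}{\varepsilon}.
\]
If $k\lesssim1$, one pair suffices. So we may assume that every quantity below
that is $\gtrsim k$ is much larger than all our polylogarithmic parameters. If
a random step fails, we may return no paths for this piece.

\subsection{Routers with Small Boundary}
Let $\cT$ be the tree of Theorem~\ref{thm:sparsifier} for $Q$, and let $z_0$ be
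a centroid of $\tau$. Delete the tree edges of load less than
\[
\theta_0=\frac{k}{32tq\beta_0(\beta+2)},
\]
and let $\cT_0$ be the component of $z_0$. Choose $z\in\cT_0$ to maximize
$K=|F_z|$. Proposition~\ref{prop:charge}(c) gives $K\ge k/\beta_0$. Put
\[
\mu=\mu_z,\qquad d^+(S)=d(S)+\mu(S),\qquad
\theta=\frac K{32tq}\ge(\beta+2)\theta_0.
\]
For $R\subseteq U$ and $v\in R$, let $\nu_R(v)$ be $\mu(v)$ plus the number of
edges from $v$ to $U-R$. Set $\nu_R=0$ outside $R$, so that its total is
$d^+(R)$.

\begin{definition}[Router]
A set $R$ is a \emph{router} if $\nu_R$ is $\beta$-linked in $Q[R]$, and
$d^+(S)\ge\theta$ whenever $R\subseteq S\subseteq U$.
\end{definition}

Every component of $Q[R]$ has positive weight, so a router is connected.

\begin{lemma}\label{lem:routers}
We can find $t$ disjoint routers in polynomial time.
\end{lemma}

\begin{proof}
Call a set $P$ \emph{large} if $d^+(P)\ge\theta$. For a partition of $U$,
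define
\[
\Psi=\sum_P\psi(d^+(P)),\qquad\psi(x)=x(1+\varepsilon\log_2x).
\]
On $[1,3n]$ the slope of $\psi$ is between $1$ and $2$. Start with the
partition into singletons. Given a partition with no large part, we find either
the routers or another such partition with smaller $\Psi$.

Let $M$ be the number of edges between parts. Since $\mu(U)=2K$, some union of
parts has $\mu$-weight between $K/2$ and $K$. By
Proposition~\ref{prop:charge}(a), $M\ge K/(4q)$. Call the sum of $d^+$ over a
family of parts its \emph{volume}. The total volume is $2M+2K\le10qM$, and each
part has volume less than $M/(8t)$.

We choose $t$ disjoint families, each of volume at most $M/(2t)$. At each
choice, at least $M/2$ edges join two unused parts. Pack the unused parts into
at most $B$ blocks of volume at most $M/(4t)$. Some union of at most two blocks
spans $e\ge M/(2B^2)$ of these edges, and this is the next family. If its
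volume is $x$, then $\varepsilon x\log_2x\le e$. So merging it into one part
changes $\Psi$ by at most $-2e+\varepsilon x\log_2x\le-1$.

Treat each family separately, starting from the current partition. Merge it,
and repeat the following while there is a large part $R$.
\begin{enumerate}
\item Apply Corollary~\ref{cor:sparse} to $Q[R]$ and $\nu_R$ with
$a=\varepsilon/8$. If it returns a cut with side weights $x\le y$, split $R$
along it. We have $\psi(x)+\psi(y)\le\psi(x+y)-\varepsilon x$, and the newly
cut edges add at most $\varepsilon x/2$. So $\Psi$ drops by at least
$\varepsilon/2$.
\item Otherwise, use a minimum cut computation to find $S\supseteq R$
minimizing $d^+(S)$. If $d^+(S)\ge\theta$, then $R$ is a router and we stop.
\item Otherwise, replace $R$ by $S$ and every other part $P$ by $P-S$, dropping
empty parts. Posimodularity gives
$d^+(P-S)+d^+(S-P)\le d^+(P)+d^+(S)$. Since $S-P\supseteq R$, the minimality of
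$S$ implies $d^+(P-S)\le d^+(P)$. So $\Psi$ drops by at least $1$.
\end{enumerate}
All large parts stay inside the union of the merged family. Hence, if every
family yields a router, these routers are disjoint. Otherwise some family
yields a partition with no large part, and we restart from it. The running time
is polynomial because $0\le\Psi=O(n)$.
\end{proof}

The choice of $z$ now controls the boundaries.

\begin{lemma}\label{lem:boundary}
For every router $R$, each centroid of $\nu_R$ lies in $\cT_0$, and
$d_G(R)\lesssim K$.
\end{lemma}

\begin{proof}
Let $z'$ be a centroid of $\nu_R$. Let $f$ be a tree edge between $z$ and $z'$,
and let $S$ be the set of vertices on the $z'$ side of $f$. Every edge of $F_z$
with an end in $S$ leaves $S$, so $\mu(S)\le d(S)$. The set $U-S$ has at most
half of $\nu_R$, so $\nu_R(U-S)\le\beta d(S)$. Therefore
\[
\theta\le d^+(S\cup R)\le d^+(S)+\nu_R(U-S)\le(\beta+2)\load(f).
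\]
Thus $\load(f)\ge\theta_0$ for every such $f$, and $z'\in\cT_0$.

Since $\nu_R\le2\Delta<\theta/2$, Proposition~\ref{prop:charge}(c) gives
$d^+(R)\le2\beta|F_{z'}|\le2\beta K$. Finally,
$d_G(R)\le d^+(R)+k\le(2\beta+\beta_0)K$.
\end{proof}

\subsection{A Tree of Routers}
\begin{lemma}\label{lem:tree}
We can arrange $2m+1$ of the routers in a rooted tree, where the root has one
child and every other node has at most two. Each tree edge has a \emph{bundle}
of $w_0\gtrsim K$ paths between its two routers. All these paths are
edge-disjoint and have no internal vertex in the $2m+1$ routers.
\end{lemma}

\begin{proof}
\emph{A sequence of routers.} If $S$ separates two routers, then
\[
\theta\le d(S)+\min\{\mu(S),\mu(U-S)\}\le3q\,d(S).
\]
So any two routers are joined by at least $\lambda=\theta/(3q)$ edge-disjoint
paths. Call two routers adjacent if at least $\lambda/t^2$ edge-disjoint paths
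join them with no internal vertex in a router. For any bipartition of the
routers, a path between the two sides contains such a subpath between them. By
pigeonhole, the adjacency graph is connected.

A spanning tree of this graph has a path on $s$ nodes or has $s$ leaves. Let
$R_1,\dots,R_s$ be these nodes, in path order in the first case. In the second
case, concatenate flows along the tree path between consecutive leaves, using
linkedness inside the intermediate routers. This sends $\lambda/t^2$ units with
congestion at most $t+\beta$ and avoids the other leaves.

In either case, flow integrality with vertex capacities gives
$w_1=\lfloor\lambda/(t^2(t+\beta)\Delta)\rfloor$ paths from $R_i$ to $R_{i+1}$
that share no edge or internal vertex. Their interiors avoid
$R_1,\dots,R_s$. Paths for different $i$ may overlap.

\emph{Removing overlaps.} Take the union of all these paths. Contract each
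$R_i$ to a terminal, and subdivide the edges at terminals. Each terminal has
degree at most $2w_1$, and fewer than $w_1$ elements cannot separate two
terminals. Apply Theorem~\ref{thm:element} until no edge joins two
non-terminals. The remaining non-terminals represent disjoint connected
subgraphs, which we call \emph{blobs}. Every bipartition of the terminals is
crossed by at least $w_1$ blobs, and every terminal touches at most $2w_1$.

Let $H$ join two terminals if at least $w_1/(3s^2)$ blobs touch both. Discard
the blobs that touch two terminals nonadjacent in $H$. There are at most
$w_1/3$ of them. Suppose $H-W$ has $p\ge2$ components. For each component, at
least $2w_1/3$ remaining blobs touch both it and $W$, and these touch no other
component. Hence $p\cdot2w_1/3\le2w_1|W|$, that is, $p\le3|W|$. Taking
$W=\emptyset$ shows that $H$ is connected.

Theorem~\ref{thm:win} gives a spanning tree of $H$ of maximum degree at most
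$6$. Root it at a leaf and, recursively, keep only the two largest child
subtrees. A subtree with $N$ nodes keeps at least $N^{1/3}$. Indeed, if its two
largest child subtrees have sizes $x^3\ge y^3\ge0$, then
$N\le1+x^3+4y^3\le(1+x+y)^3$.

So at least $2m+1$ nodes remain. Delete leaves until exactly $2m+1$ remain.
Give each tree edge $w_0=\lfloor w_1/(3s^3)\rfloor$ private blobs that touch
both its ends, and take one path through each blob.
\end{proof}

\subsection{An Immersed Expander}
A \emph{port} is an end of a bundle path. Different ports of a router $R$ come
from different boundary edges, so at most $\nu_R(v)$ of them lie at $v$.

\begin{lemma}\label{lem:expander}
With constant probability, we find a graph $X$ immersed in $Q$ that has
expansion $\phi\gtrsim1$ and contains $\gtrsim K$ ports of the root router.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:pairing} to each non-root router $R$, and let $H_R$ be the
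resulting graph $Y-J$. The weight $\nu_R$ is $\beta'$-linked in $H_R$, where
$\beta'=\beta(1+96\ln n)$. Orient $H_R$ along an Euler tour, and order the
ports of $R$ cyclically by placing each at one visit to its vertex.

\emph{Spacing the ports.} Put $\eta=1/(512m^2)$ and
$g=\lceil2\beta'/\eta\rceil$. Select $w$ paths from every bundle so that any
two selected ports on a tour are more than $2g$ positions apart. Selecting one
path excludes at most $8g$ others. So a greedy choice works if $w$ is the
largest even integer at most $w_0/(2m(8g+1))$. Note that $w\gtrsim K$.

Let $A,A'$ be disjoint sets of selected ports of $R$, of equal size. Each port
of $A$ spreads one unit evenly over the next $g$ ports along the tour. Each
port of $A'$ collects one unit evenly from the previous $g$ ports. These tour
segments are edge-disjoint.

The demand left over is bounded by $\nu_R/g$. Half the edges of every cut of
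$H_R$ point each way, so this demand has a directed routing with congestion
$2\beta'/g\le\eta$. By integrality, $H_R$ has at least $(1-\eta)|A|$
edge-disjoint directed paths from distinct ports of $A$ to distinct ports of
$A'$.

\emph{Playing the game.} Label the selected paths of the root bundle by $[w]$,
and process the other routers from the top down. When we reach $R$, the
selected ports of its parent bundle are labelled. It has at most two tasks.
\begin{itemize}
\item For each child, link the parent ports to the ports of that child's
bundle.
\item If $R$ has fewer than two children and the game is unfinished, link the
two halves of the parent ports given by the next bisection in
Theorem~\ref{thm:krv}.
\end{itemize}
At least $m$ of the $2m$ non-root routers have fewer than two children, so all
rounds are played.

For each task, take the directed paths found above. Apply Lemma~\ref{lem:two}
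to their demands, with $Z$ consisting of the selected ports and the ends of all
copied edges. Every copy of such an edge is then a trail by itself. Identifying
the copies therefore gives a graph $X_R$ immersed in $Q[R]$, with at most
$3w+d_G(R)$ vertices.

In $X_R$, each task is solved by paths for all but $\eta w$ of its sources.
Each edge lies on at most eight of these paths, since there are at most two
tasks and four identified edges. Complete each task to a bijection by adding at
most $\eta w$ \emph{fake} edges. These bijections define the labels on the
child bundles and the matching returned in the game.

\emph{Finding the expander.} Let $X_0$ consist of the graphs $X_R$ and one edge
for each selected bundle path. It is immersed in $Q$, and it has $\lesssim K$
vertices by Lemma~\ref{lem:boundary}. The fake edges are not part of $X_0$, and
there are at most $4m\eta w=w/(128m)$ of them.

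For each label, its bundle paths and parent-to-child links, including fake
ones, form a connected subgraph. Call it a \emph{line}. Consider a cut with at
least $w/4$ selected root ports on each side. This partitions the labels. If
the game succeeds, at least $w/8$ game edges cross the partition.

For each such game edge, the cut meets either its path or one of its two lines.
A line is charged by at most $m$ game edges, so a cut edge is charged at most
$8m$ times. Hence the cut has at least $w/(64m)$ edges, and at least $w/(128m)$
of them are in $X_0$. Now apply Lemma~\ref{lem:extract} to $X_0$, with the
selected root ports as the weight.
\end{proof}

\subsection{Routing Through the Expander}
\begin{proof}[Proof of Proposition~\ref{prop:piece}]
Take $X$ from Lemma~\ref{lem:expander}. Let $R$ be the root router, and let
$\nu\le\nu_R$ count its ports in $X$. Since $\nu\le\Delta$, the graph $X$ has
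$N\gtrsim K$ vertices. Choose any
\[
\kappa=\left\lfloor\tfrac12\min\{\theta_0,\ \nu(U),\ \phi N/8\}\right\rfloor
\gtrsim k
\]
pairs, and let $\tau'\le\tau$ count their terminals.

\emph{Reaching the expander.} Let $c=\lceil(\beta+\beta_0)q\rceil$. We claim
that
\begin{equation}\label{eq:reach}
\tau'(S)\le c\,d(S)+\nu(S)\qquad\forall S\subseteq U.
\end{equation}
This is clear if $q\,d(S)\ge\theta_0$. Otherwise $C(S)$ contains no edge of
$\cT_0$, so one side of the cut is far from every node of $\cT_0$. These nodes
include centroids of both $\tau$ and $\nu_R$, so
Proposition~\ref{prop:charge}(b) applies to both weights. If $S$ is far, then
$\tau'(S)\le\beta_0q\,d(S)$. If $U-S$ is far, then
$\tau'(S)\le\nu(U)\le\nu(S)+\beta q\,d(S)$. This proves \eqref{eq:reach}.

By max-flow min-cut, all $2\kappa$ terminals have paths to $V(X)$ with
congestion at most $c$, and at most $\Delta$ paths end at each vertex.

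\emph{Protecting a core.} Process these paths one at a time. Follow the current
path until it is about to use an edge on the trail of an unclaimed edge of $X$.
Claim that edge of $X$, and finish along its trail at one of its ends. If this
never happens, keep the path. The resulting walks avoid all unclaimed trails.
They have congestion at most $c+1$, and at most $2\Delta$ end at each vertex.

At most $\phi N/8$ edges are claimed. After deleting them, each cut of $X$ with
at least $N/4$ vertices on both sides still has at least $\phi N/8$ edges. By
Lemma~\ref{lem:extract}, what remains contains a subgraph $X'$ with more than
$3N/4$ vertices and expansion $\gtrsim1$.

By the expansion of $X$, all vertices outside $X'$ can simultaneously send one
unit to $V(X')$ with congestion $1/\phi$. If this flow stops on first reaching
$V(X')$, it uses no edge of $X'$.

Let $Y$ be obtained from $Q$ by deleting the edges on the trails of $X'$ and
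adding a vertex $o$ with one edge to each vertex of $X'$. We have shown that
all $2\kappa$ terminals can simultaneously send one unit to $o$ in $Y$, with
congestion at most some integer $c'\lesssim1$.

\emph{Removing the congestion.} Apply Lemma~\ref{lem:group} to these terminals
in the component of $o$, with parameter $4c'$. Greedily choose at least
$\kappa/(24c')$ pairs so that no group meets two of them. If half of the chosen
pairs have both terminals in one group, connect each such pair inside its
group's subgraph.

Otherwise, keep the $r$ chosen pairs whose terminals are in different groups.
Each of their terminals spreads one unit evenly over its group, whose members
forward it to $o$. The congestion is at most $1+c'/(4c')=5/4$. By integrality,
at least $8r/5$ of these $2r$ terminals have edge-disjoint paths to $o$. So at
least $3r/5$ pairs have such paths from both terminals.

In both cases, $\gtrsim k$ pairs have edge-disjoint simple paths in $Y$. The
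paths that avoid $o$ already lie in $Q$. Deleting $o$ from the others leaves
pairs of vertices of $X'$ to be connected, and all these vertices are distinct.
Theorem~\ref{thm:lr} connects an expected $1/\polylog(n)$ fraction of them by
edge-disjoint paths in $X'$. The corresponding trails use no edge of $Y$, which
completes the routing.
\end{proof}

\begin{remark}
Connectivity enters only through Lemma~\ref{lem:pairing}. One spanning tree
keeps the graph connected and indexes its cuts, and two more make the pairing
random. Going below six by this method would require a thin pairing built from
fewer than three trees.
\end{remark}

\end{document}
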